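\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{{\rm i}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}

\title{Primary and secondary KAM tori\\ for arbitrary analytic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small\tableofcontents}

\begin{abstract}
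\noindent
\begin{itemize}
\item[(i)] The main theorem of Biasco and Chierchia in \cite{BC17} bounds by $\e|\log\e|^\kappa$ the measure of the non--torus set of a nearly--integrable mechanical system with a generic analytic potential. We give a short proof, in which genericity is not needed:

\smallskip
{\bf Theorem} {\sl Let $n\ge2$, let $\Omega\subset\R^n$ be bounded, and let $f$ be any real--analytic function on $\T^n$. For small $\e>0$, the Diophantine Lagrangian invariant tori of
$$\tfrac12\|y\|^2+\e f(x)$$
cover $\Omega\times\T^n$ except for a set of measure at most $\e|\log\e|^{6n+12}$.}

\item[(ii)] The singularities at separatrices are not analysed. Up to logarithms, at distance $d$ from the double resonances the system averaged along a simple resonance is $(\e/d)^2$--close to a fixed pendulum. Whatever its potential, an energy layer of that thickness has area $O(\e/d)$. Since $1/d$ is integrable up to a logarithm, such layers can be discarded (\S\,\ref{sec:geo}, \S\,\ref{sec:str}).

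\item[(iii)] The twist of the pendulum is not estimated. Dilating the fast actions dilates the fast frequencies and hardly changes the slow one. As a consequence, either the averaged Hamiltonian or its exponential is Kolmogorov non--degenerate (\S\,\ref{sec:II}).

\item[(iv)] Apart from textbook analysis, the only result used without proof is the classical KAM theorem for primary tori, with polynomial constants (\S\,\ref{sec:main}).
\end{itemize}
\end{abstract}

\section{Setting and Main Theorem}

Let $\T^n=\R^n/2\pi\Z^n$. We write $\|\cdot\|$ for the Euclidean norm, $|l|=\sum|l_j|$ for $l\in\Z^n$, $y\cdot y'=\sum y_jy_j'$, and $B(y,r)$ for a closed real ball. The open complex $r$--neighborhood of a set $D$ is $D_r$, and $\T^n_s$ is the strip $\max_j|{\rm Im}\,x_j|<s$. Outer Lebesgue measure is denoted by ``meas''.

\begin{definition}
Let $H$ be real--analytic on an open subset of $\R^n\times\T^n$. A {\sl KAM torus} of $H$ is the image of a real--analytic Lagrangian embedding of $\T^n$ that carries a linear flow $\varphi\mapsto\varphi+\omega t$, with $\omega$ Diophantine\footnote{That is, $|\omega\cdot l|\ge\gamma|l|^{-\tau}$ for some $\gamma,\tau>0$ and all $l\in\Z^n\setminus\{0\}$.}, to the flow of $H$. We denote by $\cN(H)$ the set of points lying on no KAM torus, and for $Y\subset\R^n$ we put
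$$m_H(Y):=\meas\big(\cN(H)\cap(Y\times\T^n)\big).$$
\end{definition}

\begin{theorem}\label{main}
Let $n\ge2$, $s>0$, $M>0$, and let $\Omega\subset\R^n$ be bounded. There is $\e_0=\e_0(n,s,M,\Omega)>0$ with the following property. If $f:\T^n\to\R$ extends holomorphically to $\T^n_s$ with $|f|\le M$, then $H_\e:=\frac12\|y\|^2+\e f(x)$ satisfies
$$m_{H_\e}(\Omega)\le\e|\log\e|^{6n+12}\qquad\text{for all }0<\e<\e_0.$$
\end{theorem}

A potential in the class $\mathcal P_s$ of \cite{BC17} has $\sup_l|f_l|e^{|l|s}<\infty$, so it is holomorphic and bounded on $\T^n_{s/2}$. Hence Theorem~\ref{main} contains Theorem~1.1 of \cite{BC17}.

\begin{remark}
(i) Classical KAM theory gives $m_{H_\e}(\Omega)=O(\sqrt\e)$ \cite{Nei,P82}. Arnold, Kozlov and Neishtadt \cite{AKN} conjectured that the generic order is $\e$ when $n\ge3$. Secondary tori at a fixed resonance were studied in \cite{MNT}.

(ii) The bound $\e|\log\e|^\kappa$ for generic $f$ is due to Biasco and Chierchia. It was announced in \cite{BC15} and developed in \cite{BC17}. Its final form, with $\kappa=11n+4$, is in \cite{BC23}, which builds on \cite{BC20,BCaa,BCgl}; for convex integrable parts see \cite{BBCZ}. That proof uses lower bounds on the Fourier coefficients of $f$, Morse conditions, averaging with almost no loss of analyticity, logarithmic expansions of the actions at separatrices, and sublevel estimates for the twist determinant. None of these appears below. We do keep its general plan: average up to a logarithmic cut--off, integrate the averaged system at simple resonances, and apply a quantitative KAM theorem.

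(iii) For generic $f$, \cite{BC23} also shows that the non--torus set is exponentially small in the cut--off outside a neighborhood of the double resonances, and \cite[\S7]{BC17} has an intermediate estimate of the same kind. Our argument does not give this additional information.
\end{remark}

\begin{remark}\label{scaling}
Let $\Omega\subset B(0,R_\Omega)$. Divide $y$ by $\sqrt{\e M}$, rescale time, and rename $f/M$ as $f$. We obtain
\begin{equation}\label{H}
H=\tfrac12\,y\cdot y+f(x),\qquad |f|\le1\ \text{ on }\T^n_s,
\end{equation}
on the ball of radius $R:=R_\Omega/\sqrt{\e M}$. Returning to the original variables multiplies measures by $(R_\Omega/R)^n$. Theorem~\ref{main} therefore follows from the estimate
\begin{equation}\label{goal}
m_H\big(B(0,R)\big)\le C R^{n-2}(\log R)^{6n+23/2}\qquad\text{for }R\ge R_0(n,s).
\end{equation}
\end{remark}

From now on $H$ is as in \eqref{H} and $R$ is large in terms of $n$ and $s$. The letters $C$ and $c$ denote positive constants depending only on $n$ and $s$, which may increase from one occurrence to the next. We fix
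\begin{equation}\label{par}
N:=\lceil(\log R)^{5/4}\rceil,\qquad K:=(\log R)^{3/2},\qquad \alpha:=K^{n+1},\qquad\beta:=3K\alpha .
\end{equation}
Here $N$ will be the number of averaging steps and $K$ the Fourier cut--off. Note that $2^{-N}$ is eventually smaller than any fixed power of $1/R$.

\section{Geometry of resonances}\label{sec:geo}

Let $\Z^n_K$ be the set of $k\in\Z^n$ with coprime components and $|k|\le K$. The non--resonant region is
$$\Omega^0:=\{y\in B(0,R):\ |k\cdot y|\ge\beta\ \text{ for all }k\in\Z^n_K\}.$$
For $k\in\Z^n_K$ and $w_0\in k^\perp$, put $\hat k:=k/\|k\|$ and
\begin{align*}
d_k(w_0)&:=\min\{|l\cdot w_0|:\ l\in\Z^n\setminus\Z k,\ |l|\le K\},\\
Q^j_k(w_0)&:=\{w+p\hat k:\ w\in k^\perp,\ \|w-w_0\|\le j,\ |p|\le j\beta\},\qquad j=1,2,3.
\end{align*}
Thus $d_k(w_0)$ measures the distance from the double resonances. Since some coordinate vector is not in $\Z k$, we have $d_k(w_0)\le\|w_0\|$. We shall prove that
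\begin{align}
m_H(\Omega^0)&\le1,\label{est0}\\
m_H\big(Q^1_k(w_0)\big)&\le\frac{K^{n+4}}{d_k(w_0)}\qquad\text{if }\ \|w_0\|\le R\ \text{ and }\ d_k(w_0)\ge K^{n+4}.\label{est1}
\end{align}

\begin{lemma}\label{sum}
Estimates \eqref{est0} and \eqref{est1} imply \eqref{goal}.
\end{lemma}

\begin{proof}
Let $W_k$ be a maximal $1$--separated subset of $k^\perp\cap B(0,R)$. The sets $Q^1_k(w_0)$, with $k\in\Z^n_K$ and $w_0\in W_k$, cover $B(0,R)\setminus\Omega^0$. Each has volume at most $CK^{n+2}$. Using this when $d_k(w_0)<K^{n+4}$, and \eqref{est1} otherwise, we get
$$m_H\big(Q^1_k(w_0)\big)\le\frac{CK^{2n+6}}{1+d_k(w_0)}\le CK^{2n+6}\sum_{l\notin\Z k,\ |l|\le K}\frac1{1+|l\cdot w_0|}.$$
For $l\notin\Z k$, the number $\|k\|^2\|l\|^2-(k\cdot l)^2$ is a positive integer. So the projection of $l$ on $k^\perp$ has length at least $1/K$. Let $l'$ be the unit vector in its direction. For each integer $0\le j\le R$, at most $CR^{n-2}$ points of $W_k$ satisfy $j\le|l'\cdot w_0|<j+1$. Hence
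$$\sum_{w_0\in W_k}\frac1{1+|l\cdot w_0|}\le CKR^{n-2}\log R .$$
There are at most $CK^{2n}$ pairs $(k,l)$. The total is at most $1+CK^{4n+7}R^{n-2}\log R$, which gives \eqref{goal}.
\end{proof}

\section{Normal forms}\label{sec:nf}

\begin{lemma}[Averaging]\label{nf}
Let $k\in\Z^n$ (possibly $k=0$), $D\subset\C^n$ and $r\ge\alpha$. Suppose that
\begin{equation}\label{nonres}
|l\cdot y|\ge3Kr\qquad\text{for }y\in D,\quad l\in\Z^n\setminus\Z k,\quad|l|\le K .
\end{equation}
Then there is a holomorphic symplectic map $\Psi:D_r\times\T^n_{s/2}\to D_{2r}\times\T^n_s$, real at real points, such that
$$H\circ\Psi=\tfrac12\,y\cdot y+F^k(x)+g(y,x)+u(y,x),\qquad F^k(x):=\sum_{l\in\Z k,\ |l|\le K}f_le^{\ii l\cdot x}.$$
The functions $g,u$ are holomorphic and real at real points, $g$ has Fourier modes only in $\Z k$, and
\begin{equation}\label{nfest}
|g|\le(\alpha/r)^2,\qquad|u|\le2^{2-N}.
\end{equation}
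Moreover, every real point $(y,x)$ with $y\in D_{r/2}$ equals $\Psi(y',x')$ for a real point with $\|y'-y\|\le1$.
\end{lemma}

The proof is in Appendix~\ref{app}.

\begin{remark}
This is a rough version of the usual resonant normal form; compare \cite{P93} and \cite[\S3]{BC17}. We need two of its features: the bound on $g$ is quadratic in $1/r$, and the set $D$ may be complex.
\end{remark}

\subsection{The non--resonant region}\label{sec:nf0}

For $y_0\in\Omega^0$, the lemma applies with $k=0$, $D=\{y_0\}$ and $r=\alpha$. It gives $H\circ\Psi=h(y)+u$, where $h=\frac12y\cdot y+f_0+g(y)$ and $|g|\le1$. By Cauchy's estimates,
\begin{equation}\label{hess0}
\|h''(y)-{\rm Id}\|\le C/\alpha^2\qquad\text{for }y\in\C^n,\ \|y-y_0\|\le3 .
\end{equation}

\subsection{Simple resonances}\label{sec:nf1}

Fix $k$ and $w_0$ as in \eqref{est1}, and write $Q^j=Q^j_k(w_0)$. They stay fixed until the end of \S\,\ref{sec:II}. Apply Lemma~\ref{nf} with
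$$D:=\{\lambda w_0:\ \lambda\in\C,\ |\lambda-1|\le\tfrac12\},\qquad r:=\frac{d_k(w_0)}{6K}.$$
Then $K^{n+3}/6\le r\le R$ and $Q^3\subset B(w_0,r/4)$. Put
\begin{equation}\label{theta}
\eta:=(\alpha/r)^2,\qquad\theta:=K\eta,\qquad\text{so that}\quad R^{-2}\le\theta\le1 .
\end{equation}
Split $y=w+p\hat k$ and $x=\xi+q\hat k$ with $w,\xi\in k^\perp$, and use orthonormal coordinates in $k^\perp$. The symplectic form becomes $dw\wedge d\xi+dp\wedge dq$. We have $H\circ\Psi=\cH+u$, where
\begin{equation}\label{avg}
\cH=\tfrac12\,w\cdot w+P(w,p,q),\qquad P=\tfrac12p^2+V(q)+g(w,p,q).
\end{equation}
Here $V(q)=F^k(q\hat k)$ is a real trigonometric polynomial of degree at most $K$ in the angle $\|k\|q=k\cdot x$. Since $|f_l|\le e^{-|l|s}$, we have $|V|,|V'|,|V''|\le C$.

If $y\in Q^3$, then $y+tw_0+v\in D_r$ for all complex $t$ and $v$ with $|t|\le\frac12$ and $\|v\|\le1$. Cauchy's estimates therefore give
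\begin{equation}\label{cauchy}
|g|\le\eta,\qquad|\partial g|\le C\eta,\qquad|\partial\partial'g|\le C\eta\qquad\text{on }Q^3\times\T^n .
\end{equation}
Each of $\partial,\partial'$ may be the derivative along a unit vector in the variables $(w,p,q)$, {\sl or the derivative $w_0\cdot\partial_w$ along the long vector $w_0$}.

\section{The integrable structure at simple resonances}\label{sec:str}

\subsection{Regular points}

We discard the energies near the values that $V$ takes where it is almost critical. Let
$$Z:=\{q\in\R:\ V'(q)^2\le\theta|V''(q)|+\theta^2\},\qquad\cE:=\{E\in\R:\ \dist(E,V(Z))\le2\theta\}.$$

\begin{definition}
A point of $Q^2\times\T^n$ is {\sl regular} if $\frac12p^2+V(q)\notin\cE$.
\end{definition}

\begin{lemma}\label{bad}
The non--regular points of $Q^2\times\T^n$ have measure at most $CK\sqrt\theta$.
\end{lemma}

\begin{proof}
Work on one period of $V$, of length $2\pi/\|k\|\le2\pi$. The trigonometric polynomials $V'^2\pm\theta V''-\theta^2$ and $V''$ have degree at most $2K$. So $Z$ is a union of at most $CK$ intervals or points, and the period splits into at most $CK$ intervals on which $V'$ is monotone. On each of the latter, the integral of $|V''|/(|V'|+\theta)$ is at most $2\log(1+C/\theta)\le C\log R$.

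On $Z$ we have $(|V'|-\theta)(|V'|+\theta)\le\theta|V''|$. Therefore
$$\meas V(Z)\le\int_Z|V'|\,dq\le\theta\int_Z\Big(1+\frac{|V''|}{|V'|+\theta}\Big)dq\le CK\theta\log R .$$
As $V(Z)$ has at most $CK$ components, $\meas\cE\le CK\theta\log R\le K^2\theta$.

Finally, for every measurable $Y\subset\R$,
$$\meas\{p:\ \tfrac12p^2\in Y\}=\int_{Y\cap(0,\infty)}\sqrt{2/E}\,dE\le2\sqrt{2\meas Y},$$
because the integrand is decreasing. Take $Y=\cE-V(q)$ and integrate over $w$ and $x$.
\end{proof}

\subsection{The Structure Theorem}

The remainder $u$ is smaller than any power of $1/R$, so in constructing coordinates we may lose any fixed power of $R$.

\begin{definition}
A real--analytic map is {\sl tame} on a real set $\Sigma$ if it extends holomorphically to the complex $R^{-c}$--neighborhood of $\Sigma$ and is bounded there by $R^c$. For angle--valued components the bound refers to local lifts.
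\end{definition}

By Cauchy's estimates, derivatives of tame maps are tame. So are their sums, products and compositions. The same holds for implicit functions: if $F(a,b)$ is tame at a zero $(a_0,b_0)$ where $|\det\partial_bF|\ge R^{-c}$, then the solution $b(a)$ of $F=0$ is tame at $a_0$. Indeed, $L:=\partial_bF(a_0,b_0)^{-1}$ has norm at most $R^c$ by Cramer's rule. Hence $b\mapsto b-LF(a,b)$ is a contraction of the ball $\|b-b_0\|\le R^{-c'}$ whenever $\|a-a_0\|\le R^{-2c'}$, for a large enough constant $c'$. This covers reciprocals and local inverses. Along a curve of zeros, the local solutions fit together by uniqueness. We use these rules a bounded number of times.

\begin{theorem}[Structure at a regular point]\label{structure}
Let $\bar z\in Q^2\times\T^n$ be regular.

\smallskip\noindent
{\rm\bf Part I.} There are $\bar I\in\R^n$ and a symplectic map $\Phi:(I,\varphi)\mapsto(y,x)$, tame on $\{\bar I\}\times\T^n$ and not necessarily injective, such that
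$$\bar z\in\Phi(\{\bar I\}\times\T^n)\subset Q^3\times\T^n\qquad\text{and}\qquad\cH\circ\Phi=h(I).$$

\noindent
{\rm\bf Part II.} The vector $\omega:=h'(\bar I)$ and the matrix $S:=h''(\bar I)$ satisfy
\begin{equation}\label{twist}
\max\big\{|\det S|,\ |\det(S+\omega\omega^T)|\big\}\ge R^{-c}.
\end{equation}
\end{theorem}

As agreed, the constants do not depend on $f$, $k$, $w_0$ or $\bar z$.

\section{Proof of Part I: action--angle variables}\label{sec:I}

\subsection{The orbit through a regular point}

Let $(\bar w,\bar p,\bar q)$ be coordinates of $\bar z$, and let $\bar E:=P(\bar w,\bar p,\bar q)$. We take $q$ modulo $2\pi\|k\|$. This is a multiple of the period of $P$, and it makes $q\hat k$ well defined modulo $2\pi k$. Let $\Gamma$ be the component through $(\bar p,\bar q)$ of the level set $P(\bar w,\cdot,\cdot)=\bar E$ in the cylinder $[-3\beta,3\beta]\times(\R/2\pi\|k\|\Z)$. The symbols $\nabla$ and $\dive$ refer to the variables $(p,q)$.

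\begin{lemma}\label{orbit}
At the points of $\Gamma$,
\begin{align}
p^2\ge\theta\quad&\Longrightarrow\quad|P_p|\ge\sqrt\theta/2,\qquad|P_{pp}|\le2,\label{pbig}\\
p^2\le2\theta\quad&\Longrightarrow\quad|P_q|\ge\theta/2,\qquad|P_{qq}|\le4P_q^2/\theta.\label{psmall}
\end{align}
Moreover, $\Gamma$ is a periodic orbit of $P(\bar w,\cdot,\cdot)$, with period $R^{-c}\le\bar T\le R^c$.
\end{lemma}

\begin{proof}
By \eqref{cauchy}, $g$ and its first two derivatives are bounded by $C\theta/K\le\theta/2$. This gives \eqref{pbig}. It also shows that, on $\Gamma$, the function $\frac12p^2+V(q)$ stays within $\theta$ of its value at $(\bar p,\bar q)$. In particular $p^2\le4\beta^2+C$, so $\Gamma$ stays away from the boundary of the cylinder.

If $p^2\le2\theta$, then $V(q)$ is within $2\theta$ of $\frac12\bar p^2+V(\bar q)\notin\cE$. Hence $q\notin Z$, that is, $V'^2>\theta|V''|+\theta^2$. It follows that
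$$|P_q|\ge|V'|/2\ge\theta/2,\qquad|P_{qq}|\le|V''|+\theta\le V'^2/\theta\le4P_q^2/\theta .$$

Thus $\theta/2\le\|\nabla P\|\le R$ on $\Gamma$, and $\Gamma$ is a closed regular curve. The second derivatives of $P$ are bounded by $C$. So, in the disc of radius $\theta/C$ about any point of $\Gamma$, the level set is a graph of slope at most $1$ over its tangent line. Since $\Gamma$ crosses one such disc and is covered by $R^c$ of them, its length lies between $R^{-c}$ and $R^c$. The speed along $\Gamma$ is $\|\nabla P\|$, which gives the bounds on $\bar T$.
\end{proof}

\subsection{Coordinates along the orbit}

Parametrize the motion on $\Gamma$ as $\gamma(\tau)$, with $\tau=2\pi t/\bar T\in\T$. The vector field is holomorphic and bounded by $R$ on a complex neighborhood of $\Gamma$ of width $1/C$. By the local existence theorem for holomorphic differential equations, $\gamma$ is tame on $\T$. So is
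$$\nu(\tau):=\frac{2\pi}{\bar T}\,\frac{\nabla P}{\nabla P\cdot\nabla P}\big(\bar w,\gamma(\tau)\big),\qquad\text{which satisfies}\quad\det(\nu,\gamma')=1 .$$
Put $(p,q)=\gamma(\tau)+\sigma\nu(\tau)$ and $b:=\det(\nu,\nu')$. Then
$$dp\wedge dq=(1+b\sigma)\,d\sigma\wedge d\tau=d\zeta\wedge d\tau,\qquad\zeta:=\sigma+\tfrac12b(\tau)\sigma^2 .$$
Solving for $\sigma$, we get a symplectic map $(\zeta,\tau)\mapsto(p,q)$, independent of $w$ and tame on $\{0\}\times\T$. In these variables $P(\bar w,0,\tau)=\bar E$ and $P_\zeta(\bar w,0,\tau)=2\pi/\bar T$.

\subsection{The integrating map}

We now follow Liouville's construction. Solve $P(w,\zeta,\tau)=E$ as $\zeta=U(w,E,\tau)$, with $U$ tame on $\{(\bar w,\bar E)\}\times\T$ and zero there. The graph of $U(w,E,\cdot)$ is the periodic orbit $\Gamma(w,E)$ that continues $\Gamma$. Define
$$J(w,E):=\frac1{2\pi}\int_0^{2\pi}U\,d\tau,\qquad T(w,E):=\oint_{\Gamma(w,E)}dt,\qquad G(w,E):=\oint_{\Gamma(w,E)}g_w\,dt .$$
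Along the orbit $dt=U_E\,d\tau$ and $U_w=-g_wU_E$. Hence $2\pi J_E=T$ and $2\pi J_w=-G$. We can therefore invert $J=J(w,E)$ as $E=\mathtt E(w,J)$, where $\mathtt E$ is tame at $(\bar w,0)$ and
\begin{equation}\label{freq}
\mathtt E_w=G/T,\qquad\mathtt E_J=2\pi/T .
\end{equation}
The function
$$W(w,J,\tau):=\int_0^\tau\big(U(w,\mathtt E(w,J),\tau')-J\big)\,d\tau'$$
is tame and $2\pi$--periodic in $\tau$. The generating function $w\cdot\xi+J\tau+W$ defines a symplectic change of variables which keeps $w$ and satisfies
$$\zeta=J+W_\tau,\qquad\xi'=\xi+W_w,\qquad\varphi_n=\tau+W_J .$$
At $(w,J)=(\bar w,0)$ we have $U_E\mathtt E_J\equiv1$, so $W_J\equiv0$. The last equation thus has a tame solution $\tau(w,J,\varphi_n)$, with $\tau-\varphi_n$ periodic in $\varphi_n$. In the new variables $\cH=\frac12w\cdot w+\mathtt E(w,J)$.

It remains to turn $\xi'$ into angles. Choose $m$ with $k_m\ne0$, and let $e_1,\dots,e_n$ be the standard basis. Let $A:\R^{n-1}\to k^\perp$ be the isomorphism whose columns are the integer vectors $k_me_i-k_ie_m$, $i\ne m$. Then $\|A\|\le CK$ and $\|A^{-1}\|\le1$. Set
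$$\xi'=A\hat\varphi,\qquad\varphi=(\hat\varphi,\varphi_n),\qquad I=(A^Tw,J),\qquad\bar I=(A^T\bar w,0).$$
The resulting map
$$\Phi:(I,\varphi)\mapsto(y,x)=\big(w+p\hat k,\ A\hat\varphi-W_w+q\hat k\big)$$
is symplectic and tame. It is well defined on $\T^n$, because adding $2\pi$ to a component of $\varphi$ changes $x$ by an element of $2\pi\Z^n$. The image of $\{\bar I\}\times\T^n$ consists of the points with $w=\bar w$, $(p,q)\in\Gamma$ and $\xi$ arbitrary. This proves Part I. \qed

\section{Proof of Part II: non--degeneracy}\label{sec:II}

On $k^\perp$ we use the norm
$$\|v\|_*:=\min\{|t|+\|v'\|:\ v=tw_0+v',\ t\in\R,\ v'\in k^\perp\}.$$
Then $\|v\|_*\le\|v\|$ and $\|\bar w\|_*\le3$. By linearity, \eqref{cauchy} also holds for the derivatives $\partial_v:=v\cdot\partial_w$ with $\|v\|_*\le1$.

\subsection{The period hardly depends on the fast actions}

\begin{lemma}\label{period}
If $\|v\|_*\le1$, then $|\partial_vT|+\|\partial_vG\|\le CT/K$ at $(w,E)=(\bar w,\bar E)$.
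\end{lemma}

\begin{proof}
Fix a smooth $\chi_0:\R\to[0,1]$, equal to $1$ near $[0,1]$ and supported in $(-2,2)$. Put $\chi(p):=\chi_0(p^2/\theta)$. For $w=\bar w$, Lemma~\ref{orbit} allows us to define near $\Gamma$ the vector field
$$X:=\frac{1-\chi}{P_p}\,\partial_p+\frac{\chi}{P_q}\,\partial_q .$$
It satisfies $XP=1$ and
$$\dive X=-\frac{\chi'}{P_p}-(1-\chi)\frac{P_{pp}}{P_p^2}-\chi\frac{P_{qq}}{P_q^2}.$$
From \eqref{pbig}, \eqref{psmall} and $|\chi'|\le C/\sqrt\theta$ we get
\begin{equation}\label{X}
\|X\|+|\dive X|\le C/\theta\qquad\text{on }\Gamma .
\end{equation}

We claim that, for every smooth function $a(w,p,q)$,
\begin{equation}\label{var}
\partial_v\oint_{\Gamma(w,E)}a\,dt=\oint_\Gamma\big(\partial_va-\dive(a\,\partial_vg\,X)\big)\,dt\qquad\text{at }(\bar w,\bar E).
\end{equation}
To see this, let $\phi$ be a test function supported close to $\bar E$. For $w$ close to $\bar w$, integration over a thin annulus around $\Gamma$ gives
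$$\iint a\,\phi(P)\,dp\,dq=\int\phi(E)\Big(\oint_{\Gamma(w,E)}a\,dt\Big)dE .$$
Apply $\partial_v$ at $w=\bar w$. On the left, write $\partial_v\big(\phi(P)\big)=\partial_vg\;X\big(\phi(P)\big)$ and integrate by parts. The result is $\iint\big(\partial_va-\dive(a\,\partial_vg\,X)\big)\phi(P)\,dp\,dq$. As $\phi$ is arbitrary, \eqref{var} follows.

Now take $a=1$ or $a=g_{w_i}$. By \eqref{cauchy} and \eqref{X}, the integrand on the right of \eqref{var} is bounded by $C\eta/\theta=C/K$.
\end{proof}

\subsection{The frequency map}

Put $\Delta(w,E):=Tw+G$. By \eqref{freq},
\begin{equation}\label{omega}
h'\big(A^Tw,J(w,E)\big)=\frac1T\,\big(A^{-1}\Delta,\,2\pi\big).
\end{equation}
At $(\bar w,\bar E)$, Lemma~\ref{period} gives
$$\|\partial_v\Delta-Tv\|_*=\|\bar w\,\partial_vT+\partial_vG\|_*\le CT/K\le T/2\qquad\text{for }\|v\|_*\le1 .$$
So all eigenvalues of $\partial_w\Delta/T$ lie within $\frac12$ of $1$, and $|\det(\partial_w\Delta/T)|\ge2^{1-n}$.

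Differentiate \eqref{omega} with respect to $w_i$ at $(\bar w,\bar E)$. With $v_i:=\partial_{w_i}(A^Tw,J)$, which has norm at most $R^c$, we obtain
$$Sv_i=\frac1T\big(A^{-1}\partial_{w_i}\Delta,\,0\big)-\frac{\partial_{w_i}T}{T}\,\omega,\qquad i=1,\dots,n-1 .$$
Consequently
\begin{equation}\label{bruno}
|\det(Sv_1,\dots,Sv_{n-1},\omega)|=\frac{2\pi}{T}\,\big|\det(A^{-1}\partial_w\Delta/T)\big|\ge R^{-c}.
\end{equation}

\subsection{Conclusion}

Let $S^\sharp$ be the adjugate matrix of $S$. The identities
\begin{align*}
\det(Sv_1,\dots,Sv_{n-1},\omega)&=\det(v_1,\dots,v_{n-1},S^\sharp\omega),\\
\det(S+\omega\omega^T)&=\det S+S^\sharp\omega\cdot\omega
\end{align*}
hold for invertible $S$, and hence for all $S$. By the first one and \eqref{bruno}, $\|S^\sharp\omega\|\ge R^{-c}$.

In a suitable orthonormal basis, $S={\rm diag}(\lambda_i)$ and $S^\sharp={\rm diag}(\mu_i)$, with $\mu_i=\prod_{j\ne i}\lambda_j$. Then
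$$\|S^\sharp\omega\|^2=(\tr S^\sharp)\,(S^\sharp\omega\cdot\omega)-\sum_{i\ne j}\mu_i\mu_j\omega_i^2,$$
and $\mu_i\mu_j=\det S\,\prod_{m\ne i,j}\lambda_m$ for $i\ne j$. Since $h$ is tame, $\|S\|$ and $\|\omega\|$ are at most $R^c$. Using the second identity, we conclude that
$$R^{-c}\le\|S^\sharp\omega\|^2\le R^c\big(|\det S|+|\det(S+\omega\omega^T)|\big).$$
This is \eqref{twist}, and Theorem~\ref{structure} is proved. \qed

\begin{remark}
Estimate \eqref{bruno} is a quantitative form of Bruno's condition ${\rm rank}(h'',h')=n$ \cite{Bru}. That condition is known to amount to ``Kolmogorov or isoenergetic non--degeneracy''; see \cite{Roy}. The computation above makes one implication quantitative. The device used below, of replacing a Hamiltonian by a function of it in order to change its Hessian, goes back to Poincar\'e \cite{Poi}.
\end{remark}

\section{Proof of the Main Theorem}\label{sec:main}

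\subsection{The classical KAM theorem}

We use the measure estimate for primary tori of \cite{Nei,P82}, with constants that are polynomial in the data.

\begin{theorem}[{\cite[Theorem 1]{BC18}}]\label{kam}
There is $a=a(n)>0$ such that the following holds. Let $B\subset\R^n$ be a ball of radius $\rho\le\frac12$. Let $h(I)$ and $u(I,\varphi)$ be real--analytic, with holomorphic extensions to $B_\rho\times\T^n_\rho$ satisfying
$$\|h''\|\le1/\rho,\qquad|\det h''|\ge\rho,\qquad|u|\le\delta\le\rho^a .$$
Then $m_{h+u}(B)\le\rho^{-a}\sqrt\delta$.
\end{theorem}

\begin{remark}
This is a one--parameter special case of the cited theorem, with Diophantine exponent $n$. There $r_0$ and $s$ are the analyticity widths, $\mathtt M=\sup\|h''\|$, $\mu=\inf|\det h''|/\mathtt M^n$ and $\epsilon=\sup|u|/(\mathtt Mr_0^2)$. Up to factors depending on $n$, the condition $\epsilon\le\mu^8s^{4n+4}$ yields the measure bound $\max\{r_0,{\rm diam}\,B\}^n\mu^{-n-5}s^{-3n-3}\sqrt\epsilon$. Under our hypotheses each of $r_0,s,\mathtt M,\mu$ lies between two fixed powers of $\rho$.
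\end{remark}

The next lemma shows that our changes of variables need not be injective.

\begin{lemma}\label{push}
Let $F$ be a real--analytic Hamiltonian and $\Phi$ a real--analytic symplectic map into its domain. For every subset $Y$ of the domain of $\Phi$,
$$\meas\big(\cN(F)\cap\Phi(Y)\big)\le\meas\big(\cN(F\circ\Phi)\cap Y\big).$$
\end{lemma}

\begin{proof}
The map $\Phi$ preserves volume locally, so it does not increase measure. It suffices to show that it sends KAM tori onto KAM tori. Composing $\Phi$ with the embedding of a KAM torus gives a Lagrangian immersion $\iota$ that carries a Diophantine flow $\varphi+\omega t$ to the flow of $F$.

If $\iota(\varphi)=\iota(\varphi')$, then $\iota(\varphi+\omega t)=\iota(\varphi'+\omega t)$ for all $t$. Orbits are dense, so $\varphi'-\varphi$ is a period of $\iota$. The periods of an immersion form a lattice containing $2\pi\Z^n$, hence of the form $2\pi L^{-1}\Z^n$ with $L$ a non--singular integer matrix. Then $\iota\circ L^{-1}$ is an embedding of $\T^n$ with the same image. Its frequency $L\omega$ is Diophantine, since $L\omega\cdot l=\omega\cdot L^Tl$.
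\end{proof}

\subsection{Tori in the non--resonant region}

Let $y_0\in\Omega^0$ and let $\Psi$ be as in \S\,\ref{sec:nf0}. By \eqref{nfest} and \eqref{hess0}, Theorem~\ref{kam} applies to $H\circ\Psi$, with $\rho=\frac12$ and $\delta=2^{2-N}$, on every ball centered in $B(y_0,2)$. Lemma~\ref{push} and the last assertion of Lemma~\ref{nf} give
$$m_H\big(B(y_0,1)\big)\le m_{H\circ\Psi}\big(B(y_0,2)\big)\le C2^{-N/2}.$$
Since $CR^n$ such unit balls cover $\Omega^0$, estimate \eqref{est0} follows.

\subsection{Tori at simple resonances}

Let $k$, $w_0$ and $\Psi$ be as in \S\,\ref{sec:nf1}, and apply Theorem~\ref{structure} at a regular point $\bar z$. Then $H\circ\Psi\circ\Phi=h+u\circ\Phi$. According to whether the maximum in \eqref{twist} is its first or its second term, put
$$(\tilde h,\tilde u):=(h,\ u\circ\Phi)\qquad\text{or}\qquad(\tilde h,\tilde u):=\Big(e^{h-h(\bar I)},\ e^{h-h(\bar I)}\big(e^{u\circ\Phi}-1\big)\Big).$$
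In the second case $\tilde h''(\bar I)=S+\omega\omega^T$ and $\tilde h+\tilde u=\exp\big(H\circ\Psi\circ\Phi-h(\bar I)\big)$. Taking the exponential multiplies the vector field by a positive constant on each energy level, so it does not change the KAM tori.

In both cases $\tilde h$ is tame at $\bar I$ and $|\det\tilde h''(\bar I)|\ge R^{-c}$. Also, $|\tilde u|\le C2^{-N}$ on a complex $R^{-c}$--neighborhood of $\{\bar I\}\times\T^n$. Hence Theorem~\ref{kam} applies on $B=B(\bar I,\rho)$, with $\rho=R^{-c}$ and $\delta=C2^{-N}$. It gives
$$m_{H\circ\Psi\circ\Phi}(B)\le R^c2^{-N/2}.$$

The map $\Phi$ is tame and has Jacobian $1$, so it has a tame local inverse at $\bar z$. Thus $\Phi(B\times\T^n)$ contains the ball of radius $R^{-c}$ about $\bar z$ in phase space. By Lemma~\ref{push}, $\cN(H\circ\Psi)$ meets this ball in a set of measure at most $R^c2^{-N/2}$.

The radius is the same for all regular points, so $R^c$ of these balls cover the set of regular points. Add the non--regular points (Lemma~\ref{bad}) and recall that $\sqrt\theta\ge1/R$. We find
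$$m_{H\circ\Psi}(Q^2)\le CK\sqrt\theta+R^c2^{-N/2}\le CK\sqrt\theta\le\frac{CK^{n+7/2}}{d_k(w_0)}\le\frac{K^{n+4}}{d_k(w_0)}.$$
By Lemma~\ref{nf}, $\Psi(Q^2\times\T^n)\supset Q^1\times\T^n$. So Lemma~\ref{push} yields \eqref{est1}. In view of Lemma~\ref{sum} and Remark~\ref{scaling}, Theorem~\ref{main} is proved. \qed

\appendix

\section{Proof of the Averaging Lemma \ref{nf}}\label{app}

By \eqref{nonres}, $|l\cdot y|\ge r$ on $D_{2r}$ for $l\notin\Z k$, $|l|\le K$. For real $0\le j\le N$, let
$$\cD_j:=D_{2r-jr/N}\times\T^n_{s-js/(2N)},$$
and let $|\cdot|_j$ be the supremum norm on $\cD_j$. Let $\Pi$ be the projection on the Fourier modes in $\Z k$. It is an average of real translations, so it does not increase these norms. Write $h_0=\frac12y\cdot y$, $\{a,b\}=a_x\cdot b_y-a_y\cdot b_x$ and $\delta_j=2^{1-j}$.

Suppose that, after $j<N$ steps, the Hamiltonian on $\cD_j$ is $h_0+g_j+u_j$, with
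\begin{equation}\label{ind}
\Pi g_j=g_j,\quad\Pi u_j=0,\quad|g_j-\Pi f|_j\le(1-2^{-j})(\alpha/r)^2,\quad|u_j|_j\le\delta_j .
\end{equation}
This holds for $j=0$, with $g_0=\Pi f$ and $u_0=f-\Pi f$. Split $u_j=u_j^\le+u_j^>$ into the modes with $|l|\le K$ and those with $|l|>K$, and put
$$\chi_j:=\sum_{l\notin\Z k,\ |l|\le K}\frac{u_{j,l}(y)}{\ii\,l\cdot y}\,e^{\ii l\cdot x},\qquad\text{so that}\quad\{h_0,\chi_j\}=-u_j^\le .$$
Each Fourier term of $u_j$ is bounded by $\delta_j$ on $\cD_j$. Hence $|u_j^\le|_j\le CK^n\delta_j$ and $|\chi_j|_j\le CK^n\delta_j/r$. By \eqref{par} we also have
$$|u_j^>|_{j+1}\le\delta_j\sum_{|l|>K}e^{-|l|s/(2N)}\le CN^ne^{-Ks/(4N)}\delta_j\le\delta_j/4 .$$

Recall that $r\ge K^{n+1}$ and that $N/K\to0$ as $R\to\infty$. On $\cD_{j+1/2}$, Cauchy's estimates give
$$\|\partial_x\chi_j\|+r\|\partial_y\chi_j\|\le CNK^n\delta_j/r\le\delta_j/4 .$$
So for $|t|\le1$ the flow $\phi_j^t$ of $\chi_j$ maps $\cD_{j+1}$ into $\cD_{j+1/2}$, and it moves $y$ by at most $\delta_j/4$. By Taylor's formula,
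$$(h_0+g_j+u_j)\circ\phi_j^1=h_0+g_j+u_j^>+v_j,$$
where
$$v_j:=\int_0^1\big\{g_j+u_j-(1-t)u_j^\le,\ \chi_j\big\}\circ\phi_j^t\,dt .$$
The first entry of the bracket is bounded by $CK^n$ on $\cD_j$. By Cauchy's estimates again,
$$|v_j|_{j+1}\le C\,\frac{N^2}{r}\,K^n\,\frac{K^n\delta_j}{r}\le\Big(\frac\alpha r\Big)^2\frac{\delta_j}8 .$$
Thus $g_{j+1}:=g_j+\Pi v_j$ and $u_{j+1}:=u_j^>+v_j-\Pi v_j$ satisfy \eqref{ind} with $j+1$ in place of $j$. All these functions and flows are real at real points.

After $N$ steps, set
$$\Psi:=\phi_0^1\circ\dots\circ\phi_{N-1}^1,\qquad g:=g_N-\Pi f,\qquad u:=u_N+\Pi f-F^k .$$
Since $|\Pi f-F^k|_N\le Ce^{-Ks/4}\le\delta_N$, the bounds \eqref{nfest} hold.

Finally, let $(y,x)$ be real with $y\in D_{r/2}$, and apply $\phi_0^{-1},\dots,\phi_{N-1}^{-1}$ to it in this order. The total displacement of $y$ is at most $\sum_j\delta_j/4\le1$. So the point stays in $\cD_N$, and we obtain the required preimage $(y',x')$. \qed

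\end{document}
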